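# No Complete Problems and No Optimal Proof Systems Relative to a Random Oracle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, with probability one over a random oracle, none of UP, NP ∩ coNP, TFNP, the disjoint NP-pairs and the disjoint coNP-pairs has a complete problem. Consequently there is no optimal propositional proof system relative to a random oracle. We also prove, with no unproven assumption, that P ≠ NP ∩ coNP relative to a random oracle, which answers a 1981 question of Bennett and Gill. The proofs apply Istrate's "rare-or-wrong" method to the event that a machine breaks its promise.

## 1. Introduction

Krajíček and Pudlák [KP] asked whether there is an optimal propositional proof system. Closely related questions ask whether there are complete problems for UP, NP ∩ coNP, TFNP, and the classes DisjNP and DisjCoNP of disjoint NP-pairs and disjoint coNP-pairs. All the answers are conjectured to be negative; see Pudlák [Pu] and the list in [DEG]. We settle all of these questions relative to a random oracle.

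### Previous results

The conjectures are known to hold relative to oracles built by diagonalization. Such oracles were given for NP ∩ coNP by Sipser [Si], for UP by Hartmanis and Hemachandra [HH], for DisjNP by Glaßer, Selman, Sengupta and Zhang [GSSZ], and for DisjCoNP, hence TFNP, by Khaniki [Kh]. Later constructions combine several conjectures [Do, EEG], or add an infinite polynomial hierarchy [Eg]. All the conjectures fail relative to a PSPACE-complete oracle.

To my knowledge, none of them had been decided for a random oracle. Fleming et al. [F+] recently showed that PWPP and PPA do not reduce to PLS in the random oracle model. This excludes particular candidates for TFNP-completeness.

For NP ∩ coNP, even separation from P was open. Bennett and Gill [BG] proved it for a random permutation and asked about random oracles; see also [HSS]. Ghosal et al. [G+] proved the separation assuming UP ⊄ RP. Istrate [Is] obtained P-immune sets in UP ∩ coUP assuming one-way permutations.

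### New results

Throughout, $A$ is a uniformly random oracle. Reductions and proof systems may query $A$.

**Theorem 1.** With probability one, none of
$$\mathrm{UP}^A,\quad \mathrm{NP}^A\cap\mathrm{coNP}^A,\quad \mathrm{DisjNP}^A,\quad \mathrm{DisjCoNP}^A,\quad \mathrm{TFNP}^A$$
has a complete problem under polynomial-time many-one reductions.

**Corollary 2.** With probability one:

1. No $\mathrm{coNP}^A$-hard set has an optimal proof system. In particular, $\mathrm{TAUT}^A$ has none.
2. No $\mathrm{NP}^A$-hard set has a p-optimal proof system. In particular, $\mathrm{SAT}^A$ has none.
3. Neither $\mathrm{NP}^A\cap\mathrm{coNP}^A$ nor $\mathrm{TFNP}^A$ has a Turing-complete problem.

Here "hard" means many-one hard. Since $\mathrm P^A$ has complete sets, Theorem 1 already answers the question of Bennett and Gill. We prove more.

**Theorem 3.** With probability one, $\mathrm{UP}^A\cap\mathrm{coNP}^A$ contains:

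1. a $\mathrm{BQP}^A$-immune language, that is, an infinite language with no infinite subset in $\mathrm{BQP}^A$;
2. a language that requires $A$-oracle circuits of size $2^{\Omega(\sqrt N)}$ at all large input lengths $N$.

The proof of part 1 uses only a polynomial bound on the total length of the queries. It therefore refutes Tardos's conjecture [Ta] that the query analogues of P and NP ∩ coNP coincide for random oracles. It is consistent with the average-case form of that conjecture, proved by Smyth [Sm], because our hard inputs are exponentially rare and depend on the oracle.

### Method

Istrate [Is] proves immunity theorems as follows. He exposes the oracle at widely spaced lengths. At each length he shows that, conditionally on the past, a machine either accepts rarely or is often wrong. Lévy's Borel–Cantelli lemma then makes this dichotomy global.

We apply this scheme to promises. A machine that keeps its promise forever has summable conditional probabilities of breaking it. On the other hand, a machine that solves a suitable test problem must break its promise on certain rare oracle configurations.

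These facts alone are not contradictory, because the test problem's own machine runs a similar risk. Completeness supplies the contradiction. A complete problem solves two independent copies of itself, so by iteration it solves $2^t$ independent copies of the test problem. Among so many copies, the rare configurations become typical.

## 2. Definitions

All machines are clocked, with time bounds that hold for every oracle. Logarithms are binary.

A *verifier* $H$ is a polynomial-time oracle machine that takes an instance $z$ and a candidate $y$, and outputs $0$, $1$ or $\bot$. It outputs $\bot$ whenever $|y|$ exceeds a fixed polynomial in $|z|$. If $H^A(z,y)=b\in\{0,1\}$, then $y$ is a *solution* of $z$ with *label* $b$.

| Class | Promise at $z$ | $z$ is a $b$-instance if |
|---|---|---|
| UP | at most one solution | it has exactly $b$ solutions |
| DisjNP | no two solutions with different labels | some solution has label $b$ |
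| DisjCoNP | at least one solution | every solution has label $b$ |
| NP ∩ coNP | at least one solution, all with the same label | that label is $b$ |
| TFNP | at least one solution | (search problem) |

A verifier is *valid* for $A$ if it keeps the promise at every $z$. Each relativized class consists exactly of the problems defined by its valid verifiers.

A *reduction* from $G$ to $H$ is a polynomial-time oracle function $f$. For TFNP it also includes an oracle *decoder*, which takes $(z,y)$ and runs in time polynomial in $|z|$. The reduction is *correct at $z$*, relative to $A$, if $G$ keeps its promise at $z$, $H$ keeps its promise at $f^A(z)$, and:

- for the four decision classes, $f^A(z)$ is a $b$-instance whenever $z$ is;
- for TFNP, the decoder maps every solution of $f^A(z)$ to a solution of $z$.

A valid verifier is *complete* if every valid verifier has a reduction to it that is correct everywhere.

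**Stages.** Put
$$n_1=16,\qquad n_{j+1}=2^{n_j},\qquad \ell_j=2^{\sqrt{n_j}}.$$
Let $\mathcal F_j$ be generated by the bits $A(w)$ with $|w|<n_{j+1}$. A *past* at stage $j$ is an assignment $\pi$ to the bits with $|w|<n_j$, that is, an atom of $\mathcal F_{j-1}$. Every fixed polynomial in $\ell_j$ is smaller than $n_{j+1}$ for large $j$.

**Lévy's lemma** (see [Wi, §12.15]). If $E_j\in\mathcal F_j$ for all large $j$, then almost surely $E_j$ occurs infinitely often if and only if $\sum_j\Pr[E_j\mid\mathcal F_{j-1}]=\infty$.

## 3. A problem with certificates for both answers

Let $n\ge8$, $Q=2^n$ and $\mathbb F=\mathbb F_Q$. This field can be constructed in deterministic time polynomial in $n$ [Sh]. Let $\lambda\le Q$ be a power of two, possibly with negative exponent.

An *$(n,\lambda)$-block* assigns a string of $2n-\log\lambda$ bits to each *cell* $(a,v)\in\mathbb F^2$. A cell is *marked* if its string is all ones. Under the uniform distribution $\mu$ on blocks, cells are marked independently with probability $p=\lambda/Q^2$. We call a set of cells with this distribution *$p$-random*.

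Let $B$ assign to each cell an independent uniform string other than the all-ones string. Let $B[W]$ be the block obtained by marking the cells of $W$. If $W$ is $p$-random and independent of $B$, then $B[W]$ has law $\mu$.

For the rest of this section assume $\lambda\ge16$, and put
$$k=\tfrac{15}{16}\lambda,\qquad d=\tfrac18\lambda,\qquad r=4d,\qquad \eta=2e^{-\lambda/768}+\lambda^2/Q .$$

Call $W$ *spread* if $k\le|W|\le k+d$ and its cells have distinct first coordinates. Call it *regular* if, in addition, no second coordinate is zero. A block is regular if its marked set is.

A $p$-random set is irregular with probability at most $\eta$. Indeed, by the Chernoff bound the size condition fails with probability at most $2e^{-\lambda/768}$. By union bounds, the other two conditions fail with probabilities at most $\lambda^2/(2Q)$ and $\lambda/Q$.

Define the *sketch* of a set of cells, and the set of yes-instances, by
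$$\mathrm{sk}(T)=\Big(\sum_{(a,v)\in T}v\,a^i\Big)_{0\le i<r}\in\mathbb F^r,\qquad Y(W)=\{\mathrm{sk}(T):T\subseteq W,\ |T|=k\},$$
with $0^0=1$. Let $\chi_W(x)$ be the indicator of $x\in Y(W)$.

The sketch is a Reed–Solomon syndrome. Recovering a set from its syndrome and a nearby set is the idea behind secure sketches [DORS]. We use the fact that in a regular block, *any* two $k$-sets of marked cells are near each other.

**Lemma 4 (certificates).** Suppose that the marked set $W$ is regular. Then $\mathrm{sk}$ is injective on the $k$-subsets of $W$. Moreover, given $x\in\mathbb F^r$, any $k$-subset $T'\subseteq W$, and access to the block, one can compute $\chi_W(x)$ in deterministic time $\mathrm{poly}(n,\lambda)$.

*Proof.* For $e:\mathbb F\to\mathbb F$ let $\mathrm{syn}(e)=(\sum_a e(a)a^i)_{i<r}$. Any $r$ columns of the Vandermonde matrix $(a^i)_{i<r,\,a\in\mathbb F}$ are independent. Hence $\mathrm{syn}$ is injective on functions whose support has size at most $2d$.

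For $T\subseteq W$, put $e_T(a)=v$ if $(a,v)\in T$, and $e_T(a)=0$ if there is no such cell. By regularity, $e_T$ is well defined and determines $T$. Also $\mathrm{syn}(e_T)=\mathrm{sk}(T)$. If $T,T'$ are $k$-subsets of $W$, then $|T\setminus T'|=|T'\setminus T|\le d$. So $e_T-e_{T'}$ has support of size at most $2d$, which proves injectivity.

The algorithm finds the function $e$ with support of size at most $2d$ and syndrome $s=x-\mathrm{sk}(T')$. It outputs $0$ if there is none. Otherwise it forms
$$T=\{(a,v):v=e_{T'}(a)+e(a)\neq0\}.$$
It outputs $1$ exactly when $|T|=k$, $\mathrm{sk}(T)=x$, and every cell of $T$ is marked. An output of $1$ is clearly correct. Conversely, if $x=\mathrm{sk}(T^*)$ for a $k$-subset $T^*\subseteq W$, then $e=e_{T^*}-e_{T'}$, so $T=T^*$.

Finding $e$ is standard syndrome decoding. Try each support size $w\le2d$. For the correct $w$, the matrix $(s_{i+l})_{i,l<w}$ equals $M\,\mathrm{diag}(e(a))\,M^{\mathsf T}$, where $M$ is the Vandermonde matrix of the support. It is therefore invertible. So the system
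$$\sum_{i<w}c_is_{i+l}=-s_{w+l}\qquad(l<w)$$
determines the polynomial $X^w+\sum_{i<w} c_iX^i$ that vanishes on the support. Berlekamp's algorithm [Ber] finds its roots in deterministic polynomial time in characteristic two. Solve a linear system for the values of $e$, and check the result. ∎

Thus any $k$ marked cells certify the answer, whether it is yes or no. We next show that a sketch does not help to locate any marked cell.

Let $U,V$ be independent $p$-random sets. If $U$ is spread, list its cells as $(a_1,v_1),\dots,(a_m,v_m)$ in order of first coordinate. For a $k$-set $I\subseteq\{1,\dots,m\}$, let $x_I$ be the sketch of the cells indexed by $I$. Put $x(U)=x_{\{1,\dots,k\}}$ if $U$ is spread, and $x(U)=0$ otherwise.

**Lemma 5 (hiding).**

(a) Condition on $U$ being spread and on $a_1,\dots,a_m$, and fix $I$. Given also $x_I$, each fixed cell lies in $U$ with probability at most $1/Q$. Without conditioning on $x_I$, the probability that $V$ is regular and $x_I\in Y(V)$ is at most $1/Q$.

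(b) With probability at least $1-3\eta$, we have $x(U)\in Y(U)\setminus Y(V)$.

(c) Let $S$ be a random set of at most $q$ cells. If $S$ is a function of $x(U)$ and of data independent of $U$, then $\Pr[S\cap U\ne\emptyset]\le\eta+q/Q$. If $S$ is independent of $V$, then $\Pr[S\cap V\neq\emptyset]\le q/Q$.

*Proof.* Sets of equal size are equally likely. So under the conditioning in (a), the values $v_1,\dots,v_m$ are independent and uniform in $\mathbb F$.

Fix $i$. Since $k-1\ge r$, we can choose $r$ indices in $I\setminus\{i\}$. When all other values are fixed, $x_I$ is an invertible affine function of these $r$ values. Hence $(v_i,x_I)$ is uniform on $\mathbb F\times\mathbb F^r$, which proves the first assertion of (a). For the second, a regular $V$ has $|Y(V)|\le2^{2\lambda}$, and $2^{2\lambda}/Q^r\le1/Q$ because $n\ge8$.

For (b), exclude the events that $U$ is not spread and that $V$ is irregular. Then apply (a) and $1/Q\le\eta$.

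Part (c) follows by union bounds from (a) and from $p\le1/Q$. ∎

## 4. Solving the problem forces a broken promise

In this section the oracle consists of one block and a remainder $Z$. The remainder has an arbitrary distribution, independent of the block. Write $W$ for the marked set. We take $B,U,V,Z$ to be independent.

We use three atypical distributions on blocks:

- $\nu_\cup$ is the law of $B[U\cup V]$.
- $\nu_0$ is the law of $B[\emptyset]$.
- $\nu_2$ is the law of $B[\{c,c'\}]$, for an independent uniform pair of distinct cells $c,c'$.

Let $H$ be a verifier. Let $\Phi$ be a deterministic oracle algorithm that maps inputs $x$ to instances of $H$. It may come with a deterministic oracle decoder that maps $(x,y)$ to a bit.

The *$y$-run* on $x$ computes $z=\Phi(x)$, then $H(z,y)$, and then the decoder if there is one. Assume that every run makes at most $q$ queries. A run is unchanged if we alter only cells that it does not read.

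The next lemma is a probabilistic version of the certificate-combining steps used in oracle constructions such as [HH, GSSZ].

**Lemma 6.** In each part, suppose that the hypothesis holds with probability at least $1-\gamma$ when the block has law $\mu$.

(a) Let $\lambda\ge16$. *Hypothesis:* for every $x\in\mathbb F^r$, the instance $\Phi(x)$ has a solution with label $\chi_W(x)$. Then under $\nu_\cup$, with probability at least $1-2\gamma-4\eta-2q/Q$, some $\Phi(x)$ has solutions with both labels.

(b) Let $\lambda\ge16$. *Hypothesis:* for every $x\in\mathbb F^r$, every solution of $\Phi(x)$ decodes to $\chi_W(x)$. Then under $\nu_0$, with probability at least $1-2\gamma-4\eta-2q/Q$, some $\Phi(x)$ has no solution.

(c) Let $\lambda\le1/2$, and let $\Phi$ take no input. *Hypothesis:* the output of $\Phi$ has a solution if and only if $W\neq\emptyset$. Then under $\nu_2$, with probability at least $1-6\gamma/\lambda-2q/Q$, the output has at least two solutions.

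*Proof.* For (a) and (b), put $x=x(U)$. Except with probability $2\gamma+3\eta$, the hypothesis holds for both $B[U]$ and $B[V]$, and $\chi_U(x)=1$ and $\chi_V(x)=0$.

(a) Relative to $B[U]$, let $y_1$ be the least solution of $\Phi(x)$ with label $1$, and let $S_1$ be the set of cells read by its run. Define $y_0$ and $S_0$ in the same way for label $0$, relative to $B[V]$. If a solution does not exist, take the corresponding set to be empty.

The set $S_1$ is independent of $V$. The set $S_0$ is a function of $x$ and $(B,V,Z)$. By Lemma 5(c), except with probability $\eta+2q/Q$, we have $S_1\cap V=S_0\cap U=\emptyset$.

Both runs are then unchanged relative to $B[U\cup V]$. Since $\Phi$ is deterministic, they concern the same instance. That instance has solutions with both labels.

(b) Relative to $B[\emptyset]$, let $y$ be the least solution of $\Phi(x)$, and let $S$ be the set of cells read by its run. Put $S=\emptyset$ if there is no solution.

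The set $S$ is a function of $(x,B,Z)$. By Lemma 5(c), it misses $U\cup V$ except with probability $\eta+2q/Q$. Outside the exceptional events, $y$ cannot exist. If it did, it would be a solution relative to both $B[U]$ and $B[V]$, with the same decoded bit. That bit would have to be both $1$ and $0$.

(c) Under $\mu$, each of the events $|W|=0$ and $|W|=1$ has probability at least $\lambda/2$. So, except with probability $6\gamma/\lambda$, the hypothesis holds for all of $B[\emptyset]$, $B[\{c\}]$ and $B[\{c'\}]$.

Let $y$ and $y'$ be the least solutions relative to $B[\{c\}]$ and $B[\{c'\}]$, respectively. The $y$-run reads $c$, since otherwise $y$ would also be a solution relative to $B[\emptyset]$. This run is determined by $(B,Z,c)$, so the probability that it exists and reads $c'$ is at most $q/(Q^2-1)\le q/Q$. The symmetric statements hold for $y'$.

Outside the exceptional events, both runs are unchanged relative to $B[\{c,c'\}]$. One reads $c$ and the other does not, so $y\ne y'$. ∎

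For a distribution $\nu$ on blocks, put $\kappa(\nu)=\mathbb E_\mu[(\nu/\mu)^2]$. For our three distributions, the ratio $\nu/\mu$ depends only on $W$. Under $\nu_\cup$, cells are marked independently with probability $2p-p^2$. Direct calculation gives
$$
\begin{aligned}
\kappa(\nu_\cup)&=(1+p(1-p))^{Q^2}\le e^{\lambda},\\
\kappa(\nu_0)&=(1-p)^{-Q^2}\le e^{2\lambda},\\
\kappa(\nu_2)&=1/\Pr\nolimits_\mu[|W|=2]\le 8/\lambda^2\qquad(\lambda\le1/2).
\end{aligned}\tag{1}
$$
These bounds do not depend on $n$. We combine them with a standard second-moment estimate.

**Lemma 7 (planting).** Let $P$ be the law of $(X_1,\dots,X_K,Z)$, where the components are independent and each $X_i$ has law $\mu$. Let $P_i$ be the same law, except that $X_i$ has law $\nu$. For every event $E$,
$$P(E)\ \ge\ \frac1K\sum_{i=1}^KP_i(E)-\sqrt{\kappa(\nu)/K}.$$

*Proof.* The average of the $P_i$ has density $\Lambda=\frac1K\sum_i(\nu/\mu)(X_i)$ with respect to $P$. This density has mean $1$ and variance at most $\kappa(\nu)/K$. Hence $\mathbb E|\Lambda-1|\le\sqrt{\kappa(\nu)/K}$. ∎

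## 5. Proof of Theorem 1

Fix one of the five classes and a verifier $H$. There are countably many verifiers, so it suffices to show that $H$ is valid and complete with probability zero.

Let $\mathrm{Broken}_j$ be the event that $H$ breaks its promise at some instance of length at most $\ell_j$.

We define two families of verifiers, $G_m$ and $D_m$, each active at the stages $j\ge m$. On all strings other than the instances described below, their only solution is the empty string, with label $0$. This keeps all five promises.

### Step 1: the test problem

Store an $(n_j,\lambda_j)$-block in $A$ at strings of length $3n_j$. An address consists of a cell followed by an $n_j$-bit position. Let $W_j$ be the marked set of this *stage-$j$ block*.

*For the classes other than UP*, let $\lambda_j$ be the least power of two that is at least $\max(16,\log^2j)$. Call the block *good* if it is regular. The stage-$j$ instances of $G_m$ are the pairs $(1^{n_j},x)$ with $x\in\mathbb F^r$. Their solutions are the $k$-sets of marked cells, labelled by the output of the algorithm of Lemma 4. If that algorithm fails on an irregular block, the label is $0$. On a good block a solution exists, and every solution has label $\chi_{W_j}(x)$.

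*For UP*, let $\lambda_j$ be the power of two in $[j^{-2/3},2j^{-2/3})$. Call the block *good* if $|W_j|\le1$. The only stage-$j$ instance of $G_m$ is $1^{n_j}$, and its solutions are the marked cells, with label $1$.

The block fails to be good with probability at most $\eta_j=2e^{-\lambda_j/768}+\lambda_j^22^{-n_j}$ in the first case, and at most $\lambda_j^2$ in the second. Both sequences are summable. So almost surely, for all large $m$, every block from stage $m$ on is good and $G_m$ is valid.

### Step 2: the doubled problem

For a binary string $u$, define the oracle
$$A_{j,u}(w)=\begin{cases}A(w)&\text{if }|w|<n_j,\\ A(uw)&\text{if }|w|\ge n_j.\end{cases}$$
Conditionally on any past at stage $j$, the oracle $A_{j,u}$ has the same law as $A$. Also $(A_{j,u})_{j,b}=A_{j,ub}$.

The stage-$j$ instances of $D_m$ are the triples $(1^{n_j},b,z)$ with $b\in\{0,1\}$ and $|z|\le\ell_j$. Their solutions and labels are those of $z$ for $H$ relative to $A_{j,b}$.

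Let $\mathrm{Broken}'_j$ be the event that $A_{j,0}$ or $A_{j,1}$ lies in $\mathrm{Broken}_j$. For large $j$, both $\mathrm{Broken}_j$ and $\mathrm{Broken}'_j$ belong to $\mathcal F_j$, and
$$\Pr[\mathrm{Broken}'_j\mid\mathcal F_{j-1}]\le2\Pr[\mathrm{Broken}_j\mid\mathcal F_{j-1}].$$

If $H$ is valid, no $\mathrm{Broken}_j$ occurs. By Lévy's lemma, the right side is summable for almost every such oracle. By Lévy's lemma again, only finitely many $\mathrm{Broken}'_j$ occur. Thus, for almost every $A$ for which $H$ is valid, $D_m$ is valid for all large $m$.

### Step 3: failure is not rare

Fix $m$, a reduction $f$ from $G_m$ to $H$, and a reduction $g$ from $D_m$ to $H$. For $j\ge m$, let $\mathrm{Fail}_j$ be the event that at least one of the following holds:

- $\mathrm{Broken}_j$ occurs;
- the stage-$j$ block is not good;
- $f$ is not correct at some stage-$j$ instance of $G_m$;
- $g$ is not correct at some stage-$j$ instance of $D_m$.

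This event depends only on oracle strings of length $\mathrm{poly}(\ell_j)$. So it lies in $\mathcal F_j$ for large $j$.

**Claim.** For all large $j$ and every past $\pi$, we have $\Pr[\mathrm{Fail}_j\mid\pi]>1/j$.

*Proof.* Suppose that $\Pr[\mathrm{Fail}_j\mid\pi]\le1/j$, and condition on $\pi$ throughout. Write $A_u$ for $A_{j,u}$, and put
$$t=\lceil\log^3j\rceil,\qquad\gamma=(t+1)/j.$$
All asymptotic estimates below are uniform in $\pi$ and $u$.

For $u\in\{0,1\}^t$, let $X_u$ be the stage-$j$ block of $A_u$. These $2^t$ blocks occupy disjoint sets of addresses in $A$, all outside the past. They are therefore independent and uniform.

*Composing the reductions.* Fix $u=u_1\cdots u_t$. Given a stage-$j$ instance $\xi$ of $G_m$, compute
$$z_t=f^{A_u}(\xi),\qquad z_{i-1}=g^{A_{u_1\cdots u_{i-1}}}(1^{n_j},u_i,z_i)\quad(i=t,\dots,1).$$
Put $\Phi_u(\xi)=z_0$. This is a deterministic algorithm with oracle $A$.

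For TFNP, decode a solution of $z_0$ by applying the $t$ decoders of $g$, then the decoder of $f$, and finally computing the label under $G_m$ relative to $A_u$. For DisjCoNP and NP ∩ coNP, decode a solution to its own label.

Each reduction increases lengths by at most a fixed polynomial. So there is a constant $c$ such that, for every oracle, all lengths $|z_i|$ and the number of queries in any run are at most $n_j^{c^{t+2}}$. Since $n_j$ grows as a tower in $j$, this is at most $\ell_j$ for large $j$. In particular, each $(1^{n_j},u_i,z_i)$ is a stage-$j$ instance of $D_m$.

Each of the $t+1$ oracles $A,A_{u_1},A_{u_1u_2},\dots,A_u$ has the conditional law of $A$. So with probability at least $1-\gamma$, none of them lies in $\mathrm{Fail}_j$. In that case $X_u$ is good, and every reduction in the chain is correct, for every $\xi$.

*Breaking the promise.* It follows that $\Phi_u$ satisfies a hypothesis of Lemma 6, with block $X_u$ and $q=\ell_j$. We use:

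- part (a) and $\nu=\nu_\cup$ for DisjNP;
- part (b) and $\nu=\nu_0$ for DisjCoNP, NP ∩ coNP and TFNP;
- part (c) and $\nu=\nu_2$ for UP.

We have $\gamma\to0$ and $q/Q=2^{\sqrt{n_j}-n_j}\to0$. In the first two cases $\eta_j\to0$. In the third, $\gamma/\lambda_j\le(t+1)j^{-1/3}\to0$.

Hence, for every $u$, replacing $X_u$ by an independent sample from $\nu$ makes $\mathrm{Broken}_j$ occur with probability $1-o(1)$.

*Returning to the uniform oracle.* By (1), $\kappa(\nu)=2^{O(\log^2j)}=o(2^t)$ in every case. Lemma 7 with $K=2^t$ gives
$$\Pr[\mathrm{Broken}_j\mid\pi]\ge1-o(1).$$
Since $\mathrm{Broken}_j\subseteq\mathrm{Fail}_j$, this contradicts the assumption for large $j$. ∎

### Step 4: conclusion

The series $\sum1/j$ diverges. By the Claim and Lévy's lemma, $\mathrm{Fail}_j$ almost surely occurs infinitely often. This holds simultaneously for the countably many triples $(m,f,g)$.

On the other hand, consider the oracles for which $H$ is valid and complete. For almost every such oracle, Steps 1 and 2 give an $m$ such that $G_m$ and $D_m$ are valid and all blocks from stage $m$ on are good. Completeness gives reductions $f$ and $g$ that are correct everywhere. For this triple, no $\mathrm{Fail}_j$ occurs. So these oracles form a null set. ∎

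## 6. Proof of Corollary 2

The implications used here are known; for parts 1 and 2 see [Ra, BKM, Pu]. We include proofs to show that they relativize in the form stated.

A *proof system* for $L$ is a function $\Pi\in\mathrm{FP}^A$ with range $L$. It is *optimal* if, for every proof system $\Pi'$ for $L$, there is a polynomially length-bounded map $h$ with $\Pi\circ h=\Pi'$. It is *p-optimal* if $h$ can be taken in $\mathrm{FP}^A$.

Write $H_\tau$ for the machine $H$ restricted to $\tau$ steps and to candidates of length at most $\tau$. For a verifier $H$, fix a polynomial $\tau(\cdot)$ such that $H_{\tau(|z|)}$ and $H$ agree on every instance $z$.

**Part 1.** Let $L$ be $\mathrm{coNP}^A$-hard, with an optimal proof system $\Pi$. Let $\rho$ reduce the following $\mathrm{coNP}^A$ set to $L$:
$$\{(H,z,1^\tau): z\text{ does not have }H_\tau\text{-solutions with both labels}\}.$$

Define a verifier on instances $(H,z,1^\tau,1^s)$. A solution with label $b$ is a pair $(w,y)$ such that $|w|\le s$, $\Pi(w)=\rho(H,z,1^\tau)$, and $y$ is an $H_\tau$-solution of $z$ with label $b$. This is a valid DisjNP verifier.

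If $H$ is any valid DisjNP verifier, then
$$\Pi'(0w)=\Pi(w),\qquad \Pi'(1z)=\rho(H,z,1^{\tau(|z|)})$$
defines a proof system for $L$, with the empty string mapped to any member of $L$. By optimality, the strings $\Pi'(1z)$ have $\Pi$-proofs of length at most some polynomial $s(|z|)$. So $z\mapsto(H,z,1^{\tau(|z|)},1^{s(|z|)})$ reduces $H$ to our verifier. That verifier is therefore complete, contrary to Theorem 1.

**Part 2.** Let $L$ be $\mathrm{NP}^A$-hard, with a p-optimal proof system $\Pi$. Let $\rho$ reduce $\{(H,z,1^\tau):z\text{ has an }H_\tau\text{-solution}\}$ to $L$.

Consider instances $(H,z,1^\tau,w)$. If $\Pi(w)=\rho(H,z,1^\tau)$, the task is to find an $H_\tau$-solution of $z$. Otherwise the empty string is a solution. This problem is total.

For a total verifier $H$, define $\Pi'$ as in part 1. By p-optimality, a suitable $w$ can be computed from $z$ in polynomial time. So the problem is $\mathrm{TFNP}^A$-complete, contrary to Theorem 1.

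**Part 3.** Suppose $L$ is Turing-complete for $\mathrm{NP}^A\cap\mathrm{coNP}^A$. Consider the set of $(M,x,1^\tau)$ such that the deterministic machine $M$, with oracles $A$ and $L$, accepts $x$ within $\tau$ steps. It lies in the class, since the answers from $L$ can be guessed and certified. It is also many-one complete.

Suppose $H$ is Turing-complete for $\mathrm{TFNP}^A$. Given $(M,x,1^\tau)$, ask for a transcript of the first $\tau$ steps of $M^A(x)$ in which the queries to $H$ are answered consistently by solutions. This problem is total and many-one complete. Both conclusions contradict Theorem 1. ∎

## 7. Proof of Theorem 3

### Immunity

Use the blocks defined in Step 1 for the classes other than UP, and put
$$L^A=\{(1^{n_j},x):x\in Y(W_j)\}.$$
Almost surely all but finitely many blocks are regular. Then $L^A$ is infinite, and the finitely many instances from irregular blocks can be hard-wired.

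On a regular block, Lemma 4 shows that a member has exactly one witness $T$, written as a sorted list. It also shows that any $k$ marked cells certify a non-member. Hence $L^A\in\mathrm{UP}^A\cap\mathrm{coNP}^A$.

We use the hybrid bound of [BBBV]. Suppose a quantum algorithm makes $q$ queries, and its $i$-th query has total squared amplitude $m_i(S)$ on a set $S$ of addresses. Changing the oracle on $S$ changes the acceptance probability by at most $4\sum_i\sqrt{m_i(S)}$.

Fix a polynomial-time quantum oracle machine $M$, making $q=\mathrm{poly}(n_j)$ queries at stage $j$. Define two events, both in $\mathcal F_j$ for large $j$:

- $\mathrm{Right}_j$: the block is regular, and $M$ accepts some $(1^{n_j},x)$ with $x\in Y(W_j)$ with probability at least $2/3$.
- $\mathrm{Wrong}_j$: $M$ accepts some $(1^{n_j},x)$ with $x\in\mathbb F^r\setminus Y(W_j)$ with probability greater than $1/3$.

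Fix a past. Couple two oracles that have stage-$j$ blocks $B[U]$ and $B[V]$ and the same remainder $Z$. Condition on $U$ being spread and on its first coordinates, and fix an index set $I$.

Given $(B,Z,x_I)$, the computation of $M$ on $(1^{n_j},x_I)$ relative to $B[\emptyset]$ is fixed. By Lemma 5(a), each cell lies in $U$ with conditional probability at most $1/Q$. The same holds for $V$.

Compare each of $B[U]$ and $B[V]$ with $B[\emptyset]$, using the hybrid bound and Jensen's inequality. The acceptance probabilities relative to $B[U]$ and $B[V]$ have expected absolute difference at most $8q/\sqrt Q$. By Markov's inequality, they differ by $1/3$ or more with probability at most $24q/\sqrt Q$. Also, by Lemma 5(a), the probability that $V$ is regular and $x_I\in Y(V)$ is at most $1/Q$.

Take a union bound over the at most $2^{2\lambda_j}$ sets $I$, and exclude irregular $V$. Outside these events, $\mathrm{Right}_j$ for the first oracle implies $\mathrm{Wrong}_j$ for the second. This gives the rare-or-wrong inequality
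$$\Pr[\mathrm{Wrong}_j\mid\mathcal F_{j-1}]\ \ge\ \Pr[\mathrm{Right}_j\mid\mathcal F_{j-1}]-\eta_j-2^{2\lambda_j}\Big(\frac{24q}{2^{n_j/2}}+\frac1{2^{n_j}}\Big).$$

The error terms are summable. By Lévy's lemma, almost surely, if $\mathrm{Right}_j$ occurs infinitely often then so does $\mathrm{Wrong}_j$. A bounded-error machine for an infinite subset of $L^A$ would have infinitely many $\mathrm{Right}_j$ and no $\mathrm{Wrong}_j$. There are countably many machines, so $L^A$ is almost surely $\mathrm{BQP}^A$-immune.

### Circuit size

For each $n\ge20$, store $R=2^{\lfloor n/4\rfloor}$ disjoint $(n,\lambda)$-blocks in the oracle, at polynomial-time computable addresses. Here $\lambda$ is the least power of two that is at least $768n$. Let $W_{n,i}$ be the marked set of block $i$. The *level-$n$ problem* is to decide, given $(i,x)$, whether $x\in Y(W_{n,i})$.

Its inputs have $\Theta(n^2)$ bits. At input length $N$, our language uses the largest level whose inputs fit and ignores the remaining bits. Thus $n=\Theta(\sqrt N)$.

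Since $\sum_nR\eta<\infty$, almost surely only finitely many blocks are irregular. As before, the language is in $\mathrm{UP}^A\cap\mathrm{coNP}^A$.

Fix an oracle circuit $C$ with at most $s=2^{n/10}$ wires, and fix the oracle outside the level-$n$ blocks. Test $C$ in rounds as follows.

1. Expose the first unexposed block, say block $i$.
2. With probability $1/2$ put $x=x(W_{n,i})$. Otherwise put $x=x(U)$ for a fresh $p$-random set $U$.
3. Evaluate $C(i,x)$, exposing every block it queries, and check its answer.

A round exposes at most $s+1$ blocks, so we can perform $\lfloor R/(s+1)\rfloor$ rounds. Given the earlier rounds, the unexposed blocks are independent and uniform.

In the two branches of step 2, the pair consisting of block $i$ and $x$ is distributed as $(B[U],x(U))$ and as $(B[V],x(U))$, respectively. Couple the branches in this way. Let $S$ be the set of cells of block $i$ that $C(i,x)$ reads when that block is $B[\emptyset]$.

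By Lemma 5, with probability at least $1-4\eta-2s/Q$, the set $S$ misses $U\cup V$ and $x\in Y(U)\setminus Y(V)$. Then $C$ gives the same answer in both branches, so it is wrong in one of them. For large $n$, each round therefore finds an error with conditional probability at least $1/3$.

Hence $C$ solves the level-$n$ problem with probability at most
$$(2/3)^{\lfloor R/(s+1)\rfloor}=2^{-\Omega(2^{0.15n})}.$$
There are $2^{O(s\log s)}=2^{O(n2^{0.1n})}$ such circuits. By a union bound and the Borel–Cantelli lemma, almost surely no circuit of size $2^{n/10}$ solves level $n$, for all large $n$. Since $n=\Theta(\sqrt N)$, this proves the bound. ∎

## 8. Remaining questions

For UP and the two classes of disjoint pairs, Theorem 1 concerns many-one reductions. It does not decide whether Turing-complete problems exist. Also, the certificates of non-membership in Lemma 4 are not unique. So our argument does not separate P from UP ∩ coUP, for which Istrate's conditional theorem [Is] is not subsumed.
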